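\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\le{\leqslant}\def\ge{\geqslant}
\def\eps{\varepsilon}
\def\d{\,\mathrm d}
\def\bfz{\mathbf z}
\def\dbQ{\mathbb Q}\def\dbR{\mathbb R}\def\dbT{\mathbb T}\def\dbZ{\mathbb Z}
\def\cA{\mathscr A}\def\cC{\mathscr C}\def\cE{\mathscr E}\def\cF{\mathscr F}
\def\cI{\mathscr I}\def\cK{\mathscr K}\def\cN{\mathscr N}\def\cP{\mathscr P}
\def\cZ{\mathscr Z}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\meas}{meas}

\begin{document}
\title[Diagonal equations of arbitrary degrees]{Diagonal equations of arbitrary degrees:\\ a linear bound for the Hasse principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the smooth Hasse principle for highly non-singular systems of diagonal equations, of arbitrary and possibly repeated degrees, when the number of variables exceeds an absolute constant times the total degree. The proof rests on a mean value estimate of optimal order for smooth Weyl sums with any set of exponents.
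\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the Diophantine system
\begin{equation}\label{1.1}
a_{ki1}x_1^k+a_{ki2}x_2^k+\ldots+a_{kis}x_s^k=0\qquad (k\in\cK,\ 1\le i\le r_k),
\end{equation}
where $\cK$ is a finite set of natural numbers and the coefficients are integers. There are $r_k\ge1$ equations of degree $k$, and the \emph{total degree} is
$$K=\sum_{k\in\cK}kr_k.$$
Let $\cN(P)$ count the integral solutions with $|x_j|\le P$ for all $j$. If the system has non-singular solutions over $\dbR$ and over every $\dbQ_p$, and $s$ is large enough, then $\cN(P)$ should have order $P^{s-K}$. A rank condition is needed to keep the system from concealing an equation in few variables. As in \cite{BP}, we call \eqref{1.1} \emph{highly non-singular} when, for each $k\in\cK$, any $r_k$ columns of the matrix $(a_{kij})_{i,j}$ are linearly independent. If no degree is repeated, this only asks that the coefficients be non-zero.

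The prediction is of interest for $s>K$, and square-root cancellation in the circle method would confirm it for $s>2K$. It has remained open whether any fixed multiple of $K$ suffices. To describe what is known, write $t=\card\cK$ and $k^*=\max\cK$, and suppose for the moment that no degree is repeated. The main conjecture in Vinogradov's mean value theorem, now a theorem \cite{BDG,W19}, covers the range $s>k^*(k^*+1)$. Wooley's work on exponential sums over smooth numbers \cite{W97} requires a number of variables of order $tk^*\log k^*$. Brandes and Parsell \cite{BP} combine bounds of these two kinds when degrees are repeated. Apart from small degrees, the total degree is matched in order of magnitude only when $\cK$ contains a positive proportion of the integers up to $k^*$.

For $t=1$ the logarithm was removed very recently. Chow and Dietmann \cite{CD} proved that $G(k)\ll k$ in Waring's problem, improving on the bound $G(k)\le\lceil k(\log k+4.20032)\rceil$ of Br\"udern and Wooley \cite{BW23}. The implicit constant is studied in \cite{D1,D2}, and \cite{D1} includes an application to simultaneous equations. The new moment estimates in these papers involve one exponent at a time. We obtain a linear bound for every configuration of degrees.

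\begin{theorem}\label{thm1.1}
There is an absolute constant $C$ with the following property. Suppose that the system \eqref{1.1} is highly non-singular, that $s\ge CK$, and that there are non-singular solutions over $\dbR$ and over $\dbQ_p$ for every prime $p$. Then $\cN(P)\gg P^{s-K}$.
\end{theorem}

For a pair of equations of degrees $k$ and $l<k$, the order of the number of variables falls from $k\log k$ to $k$. For the degrees $1,2,4,\ldots,2^n=k$ it falls from $k(\log k)^2$ to $k$, and for the degrees $1,2,\ldots,\lfloor\sqrt k\rfloor,k$ it falls from $k^{3/2}\log k$ to $k$. Our constant $C$ is effective but large. For small degrees the theorem therefore does not compete with results such as \cite{BW16}, where $r$ cubic equations are treated in $6r+1$ variables. Also, since some of the variables are restricted to smooth numbers, we obtain a lower bound for $\cN(P)$ rather than an asymptotic formula.

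Theorem \ref{thm1.1} is deduced from a mean value estimate. Given $R\in\mathbb N$, let $\cA=\cA_R(P)$ be the set of natural numbers $x\le P$ that are divisible by $R$ distinct primes from the interval
\begin{equation}\label{1.2}
P^{1/(R+1)}<p\le P^{2/(2R+1)}.
\end{equation}
Each $x\in\cA$ factorises uniquely as $x=dy$, where $d$ is a product of $R$ distinct such primes and $y\le P/d<P^{1/(R+1)}$. In particular, $x$ has no prime factor exceeding $P^{1/R}$. Since $d\le P^{2R/(2R+1)}$, Mertens' theorem gives
\begin{equation}\label{1.3}
\sum_d\frac1d\to\kappa,\qquad \card\cA\sim\kappa P,\qquad\text{where}\quad \kappa=\frac1{R!}\Big(\log\frac{2R+2}{2R+1}\Big)^R.
\end{equation}
Let $J_u(P;\cK)$ be the number of solutions, with $x_i,y_i\in\cA$, of the system
$$x_1^k+\ldots+x_u^k=y_1^k+\ldots+y_u^k\qquad(k\in\cK).$$

\begin{theorem}\label{thm1.2}
There is an absolute constant $C_0\in\mathbb N$ with the following property. Let $\cK$ be a finite non-empty set of natural numbers with sum $K$, and let $R\ge K^3$. Then, for all integers $u\ge C_0K$, one has $J_u(P;\cK)\ll P^{2u-K}$.
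\end{theorem}

The reverse inequality holds for every $u$, by Cauchy's inequality. The diagonal solutions show that the upper bound fails for $u<K$. Thus, up to the value of $C_0$, Theorem \ref{thm1.2} is best possible for every $\cK$.

Our proof builds on the method of factors and fibres of Chow and Dietmann \cite{CD}. A Weyl sum over $\cA$, evaluated at $(\alpha_k)$, is an average of shorter sums evaluated at the points $(p^k\alpha_k)$. If this dilation has small fibres on the set where the sum is large, then the measure of that set is controlled by the corresponding measure for the shorter sum. For one exponent, Chow and Dietmann bound the fibres through a Gram matrix, in the manner of Hal\'asz and Montgomery (see \cite{M}). They estimate its entries on progressions along which the phase has low degree, and they allow the modulus to grow as the values under study become larger. It is this last device that removes the logarithm. We use all of these ideas.

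Several exponents bring two further difficulties. The first is that the phase may now be stationary to high order on a residue class. As in \cite{W97}, we respond by working with tuples of variables that are in general position modulo $p$. We need to do so at an individual large value, however, and in \S2 we show that this is possible for all but a bounded number of primes.

The second difficulty is the shape of a fibre. It is a coset of a group of order $p^K$ and exponent $p^{k^*}$, and treating it in one piece leads to $tk^*$ in place of $K$. We filter the group by the exponents $p^h$, with $h$ running through a dyadic sequence. At level $h$ only the degrees $k>h$ take part, and the total cost is proportional to $K$. The price is that the lower levels act as an uncontrolled perturbation of the phase, and this prevents a direct use of the Gram matrix. In \S4 we show that large fibres for many individual primes would allow one to walk along the fibres of several primes in turn, and to extract from these walks a code of large minimum distance. Two words of this code differ at the top level for half of the primes. In \S3 we find that this is enough for cancellation, whatever happens at the lower levels. The resulting inequality is iterated in \S5, and Theorem \ref{thm1.2} follows in \S6. The remaining two sections contain the application to \eqref{1.1}.

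\emph{Notation.} We write $e(z)=e^{2\pi iz}$ and $\dbT=\dbR/\dbZ$, and $\|z\|$ is the distance from $z$ to the nearest integer. The letter $p$ denotes a prime, and $P$ is large. Statements involving $\eps$ hold for every $\eps>0$. The constants $C,C_0,C_1,C_2$ are absolute. Implicit constants may depend on $\cK$, $R$, $\eps$, the number of variables and the coefficients of \eqref{1.1}. In \S\S2--6 we fix $\cK$ and $R$ as in Theorem \ref{thm1.2}, so that $K$ is the sum of the $t$ elements of $\cK$ and
\begin{equation}\label{1.4}
t(t+1)\le2K.
\end{equation}
For a vector $\alpha=(\alpha_k)_{k\in\cK}$ we put
$$\psi_\alpha(x)=\sum_{k\in\cK}\alpha_kx^k\qquad\text{and}\qquad m\circ\alpha=(m^k\alpha_k)_{k\in\cK}.$$
Then $\psi_\alpha(mx)=\psi_{m\circ\alpha}(x)$. For a non-zero integer $m$, the map $\alpha\mapsto m\circ\alpha$ preserves Haar measure on $\dbT^t$, and its kernel has order $|m|^K$.

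\section{Tuples in general position}
The following hypotheses are in force in this section and the next two. The number $X$ is large, and
\begin{equation}\label{2.1}
X^{1/(R+2)}\le Q\le X^{1/(50K)},\qquad V=X^\sigma,\qquad 0<\sigma\le1/20000.
\end{equation}
We are given a set $\cP$ of primes in $(Q,2Q]$. These primes exceed $K$, and there are at most $Q$ of them. We are also given complex numbers $c(x)\ll1$, and we put
$$F(\alpha)=\sum_{1\le x\le X}c(x)e(\psi_\alpha(x)),\qquad E=\{\alpha\in\dbT^t:|F(\alpha)|\ge X/V\}.$$

For an integer $h\ge0$, let $t_h$ be the number of $k\in\cK$ with $k>h$. Suppose that $t_h\ge1$, and put $n=4t_h$. For $\bfz\in\dbZ^n$ define
$$\Gamma(\bfz)=(z_1^k+\ldots+z_n^k)_{k\in\cK},\qquad \Delta(\bfz)=\prod_{I}\det\big(z_i^k\big)_{i\in I,\ k\in\cK,\ k>h},$$
where $I$ runs over the subsets of $\{1,\ldots,n\}$ with $t_h$ elements. A non-zero polynomial with at most $t_h$ terms has fewer than $t_h$ positive roots, by Descartes' rule of signs. Hence $\Delta(\bfz)\ne0$ when the $z_i$ are positive and distinct. Let $\cZ(m)$ be the set of $\bfz\in\dbZ^n\cap[1,X]^n$ with $(\Delta(\bfz),m)=1$, and write
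$$\Phi_m(\beta)=\sum_{\bfz\in\cZ(m)}e(\beta\cdot\Gamma(\bfz)).$$
For a finite set $\cC\subset\dbT^t$, let $\lambda_m(\cC)$ be the largest eigenvalue of the Gram matrix $(\Phi_m(\alpha-\alpha'))_{\alpha,\alpha'\in\cC}$.

Deleting the tuples outside $\cZ(m)$ from $F(\alpha)^n$ might destroy a large value. We avoid this by examining all divisors of $\Delta(\bfz)$ simultaneously.

\begin{lemma}\label{lem2.1}
Let $h$ be as above, and let $N\ll1$ be a natural number. To each $\alpha\in E$ one may attach a set $\cE(\alpha)$ of $O(1)$ primes so that the following holds. Suppose that $\cC\subset E$ is finite, and that $m$ is a product of $N$ distinct primes from $\cP$, none of which lies in $\cE(\alpha)$ for any $\alpha\in\cC$. Then
$$\card\cC\ll V^{2n}X^{-n}\lambda_m(\cC).$$
\end{lemma}

\begin{proof}
Put $c(\bfz)=c(z_1)\cdots c(z_n)$ when $z_1,\ldots,z_n$ are distinct integers in $[1,X]$, and $c(\bfz)=0$ otherwise. Let $d$ run over the squarefree numbers composed of primes from $\cP$, including $d=1$, and define
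$$U_\alpha(d)=\sum_{\bfz:\,d\mid\Delta(\bfz)}c(\bfz)e(\alpha\cdot\Gamma(\bfz)).$$
When $c(\bfz)\ne0$ we have $0<|\Delta(\bfz)|\le X^{O(1)}$. By \eqref{2.1}, there is a number $B\ll1$ such that each of these values $\Delta(\bfz)$ has at most $B$ prime factors in $\cP$. In particular, $U_\alpha(d)=0$ unless $d$ has at most $B$ prime factors.

Let $\alpha\in E$. Inclusion and exclusion over the patterns of coincidences among the $z_i$ gives
$$U_\alpha(1)=F(\alpha)^n+O\Big(\sum_{0\le j<n}|F(\alpha)|^jX^{(n-j)/2}\Big).$$
Since $|F(\alpha)|\ge X^{2/3}$, it follows that
$$\Sigma_\alpha=\sum_d|U_\alpha(d)|^2\ge|U_\alpha(1)|^2\gg(X/V)^{2n}.$$
Let $\cE(\alpha)$ consist of the primes $p\in\cP$ for which
$$\sum_{d:\,p\mid d}|U_\alpha(d)|^2>4^{-N-1}N^{-1}\Sigma_\alpha.$$
The sum of the left hand side over all $p$ is at most $B\Sigma_\alpha$, so $\card\cE(\alpha)\ll1$.

Now take $\cC$ and $m$ as in the lemma, and let $\alpha\in\cC$. Define $U_\alpha(d;m)$ in the same way as $U_\alpha(d)$, but with $\bfz$ restricted to $\cZ(m)$. This vanishes when $(d,m)>1$, and otherwise
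$$U_\alpha(d;m)=\sum_{l\mid m}\mu(l)U_\alpha(dl).$$
Hence the vector $(U_\alpha(d;m)-U_\alpha(d))_d$ is a sum of $2^N$ vectors, each of euclidean norm at most
$$\Big(\sum_{(d,m)>1}|U_\alpha(d)|^2\Big)^{1/2}\le2^{-N-1}\Sigma_\alpha^{1/2}.$$
The triangle inequality therefore yields
$$\sum_d|U_\alpha(d;m)|^2\ge\tfrac14\Sigma_\alpha\gg(X/V)^{2n}.$$
On the other hand, $\lambda_m(\cC)$ is the square of the operator norm of the matrix with entries $e(\alpha\cdot\Gamma(\bfz))$, indexed by $\alpha\in\cC$ and $\bfz\in\cZ(m)$. Thus
$$\sum_d\sum_{\alpha\in\cC}|U_\alpha(d;m)|^2\le\lambda_m(\cC)\sum_d\sum_{\bfz:\,d\mid\Delta(\bfz)}|c(\bfz)|^2\ll2^BX^n\lambda_m(\cC).$$
The lemma follows on comparing the last two displays.
\end{proof}

\section{Separated sets of large values}
We now introduce the filtration mentioned in \S1, and bound the eigenvalue in Lemma \ref{lem2.1} for sets $\cC$ of a special kind. Let
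$$G_p(h)=\{\beta\in\dbT^t:p^{\min(h,k)}\beta_k=0\text{ for all }k\in\cK\}.$$
These groups increase with $h$. The group $G_p(0)$ is trivial, and when $t_h=0$ the group $G_p(h)$ is the kernel $G_p$ of the map $\alpha\mapsto p\circ\alpha$. Put
\begin{equation}\label{3.1}
D=\big\lfloor\min\{(2000\sigma)^{-1/2},\,3K^{1/6}\}\big\rfloor,
\end{equation}
so that $D\ge3$. Define the \emph{levels} $h_j$ by
$$h_0=0,\qquad h_1=2D(D+1),\qquad h_{j+1}=2h_j\quad(j\ge1).$$
In what follows $h<h'$ are consecutive levels with $t_h\ge1$, and $n=4t_h$ as before. We take
\begin{equation}\label{3.2}
N=\Big\lfloor\frac{\log X}{2h_1\log Q}\Big\rfloor\quad(h=0),\qquad N=\Big\lfloor\frac{D\log X}{8h\log Q}\Big\rfloor\quad(h>0).
\end{equation}
Since $h_1\le\frac83D^2\le24K^{1/3}$ and $h<K$, it follows from \eqref{2.1} that $1\le N\ll1$. In particular, $N$ is at least half the number of which it is the integer part.

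Let $m$ be a product of $N$ distinct primes from $\cP$. We say that $\beta\in\dbT^t$ is \emph{$m$-spread} if
$$\beta=\sum_{p\mid m}\beta^{(p)}\qquad\text{with}\qquad\beta^{(p)}\in G_p(h'),$$
and $\beta^{(p)}\notin G_p(h)$ for at least $N/2$ of the primes $p\mid m$. A set $\cC$ is \emph{$m$-separated} if the difference of any two distinct elements is $m$-spread.

We require Weyl's inequality in the form given in \cite[Theorem 5]{B}. If a real polynomial $\varphi$ of degree $D\ge3$ has leading coefficient $a/q$ in lowest terms, then
\begin{equation}\label{3.3}
\sum_{1\le y\le Y}e(\varphi(y))\ll Y^{1+\eps}\big(q^{-1}+Y^{-1}+qY^{-D}\big)^{1/(D(D-1))}.
\end{equation}
The reduction to degree $D$ in the next proof is adapted from \cite[Lemma 3.1]{CD}.

\begin{lemma}\label{lem3.1}
If $h>0$ and $\beta$ is $m$-spread, then $\Phi_m(\beta)\ll X^{n-n/(512D^2)}$.
\end{lemma}

\begin{proof}
For $p\mid m$, let $p^{v}$ be the order of $\beta^{(p)}$, and write $\beta^{(p)}=p^{-v}(b_k)_{k\in\cK}$ with integers $b_k$. Here $v$ and the $b_k$ depend on $p$, and $v\le h'=2h$. Put
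$$\Theta_p(x)=\sum_{k\in\cK,\ k\ge D}\binom kDb_kx^{k-D}.$$
Call $p$ \emph{active} if $\beta^{(p)}\notin G_p(h)$, and suppose that there are $N'\ge N/2$ active primes. For such a prime we have $v>h$. The coordinates of $\beta^{(p)}$ with $k\le h$ have order at most $p^h$, so $p\mid b_k$ for these $k$, while $p\nmid b_k$ for some $k>h$. Since $D\le h$ and $p>K$, the polynomial $x^D\Theta_p(x)$ is, modulo $p$, a non-trivial linear combination of the monomials $x^k$ with $k\in\cK$ and $k>h$. If $\bfz\in\cZ(m)$, it follows that $p\mid\Theta_p(z_i)$ for fewer than $t_h=n/4$ indices $i$.

Call $p$ \emph{good for} $x$ if $p$ is active and $p\nmid\Theta_p(x)$. When $\bfz\in\cZ(m)$, there are fewer than $nN'/4$ pairs $(i,p)$ in which $p$ is active but not good for $z_i$. Consequently, at least $n/2$ of the $z_i$ have at least $N'/2\ge N/4$ good primes. Both goodness and the condition $(\Delta(\bfz),m)=1$ depend only on residues modulo $m$. We split $\Phi_m(\beta)$ into at most $m^n$ residue classes, on each of which the sum factorises. It then suffices to show that
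\begin{equation}\label{3.4}
\sum_{\substack{1\le x\le X\\ x\equiv\xi\ (\mathrm{mod}\ m)}}e(\psi_\beta(x))\ll m^{-1}X^{1-1/(256D^2)}
\end{equation}
whenever at least $N/4$ primes are good for $\xi$.

Put $l_p=\lceil v/(D+1)\rceil$ when $p$ is good for $\xi$, and $l_p=\lceil2h/D\rceil$ for the other primes $p\mid m$. Let $A=\prod_{p\mid m}p^{l_p}$ and $Z=Q^{Nh/D}$. Then $1\le l_p\le3h/D$, and by \eqref{3.2} we have
$$X^{1/16}\le Z\le X^{1/8},\qquad m\mid A,\qquad A\ll Z^3.$$
Consider a progression $x=x_0+Ay$ with $x_0\equiv\xi\pmod m$. In $\psi_\beta(x_0+Ay)$, the powers $y^j$ with $j>D$ have integral coefficients, because $(D+1)l_p\ge v$ for every $p\mid m$. The coefficient of $y^D$ is congruent modulo $1$ to
$$\sum_{p\mid m}A^D\Theta_p(x_0)p^{-v}.$$
The primes that are not good contribute integers to this sum. For a good prime, the inequalities $2h\ge v>h\ge2D(D+1)$ give
$$\frac{2h}D\ge v-Dl_p\ge\frac v{D+1}-D\ge\frac h{2(D+1)}\ge\frac h{4D}.$$
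The denominator $q$ of this coefficient is therefore the product of $p^{v-Dl_p}$ over the good primes, and
$$X^{1/256}\le Z^{1/16}\le q\ll Z^2\le X^{1/4}.$$
The variable $y$ runs over an interval of length $Y\asymp X/A\gg X^{5/8}$. By \eqref{3.3}, the sum over $y$ is $O(YX^{-1/(256D^2)})$. Summing over the $A/m$ progressions gives \eqref{3.4}.
\end{proof}

From now on, the sets $\cE(\alpha)$ are those supplied by Lemma \ref{lem2.1} for the level $h$ under consideration, with $N$ as in \eqref{3.2}.

\begin{lemma}\label{lem3.2}
Let $\cC\subset E$ be $m$-separated, and suppose that no prime factor of $m$ lies in $\cE(\alpha)$ for any $\alpha\in\cC$. Then $\card\cC\ll V^{2n}$.
\end{lemma}

\begin{proof}
Suppose first that $h>0$. The largest eigenvalue of a Hermitian matrix is at most its largest absolute row sum, so Lemma \ref{lem3.1} gives
$$\lambda_m(\cC)\ll X^n+X^{n-n/(512D^2)}\card\cC.$$
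By \eqref{3.1} we have $V^{2n}\le X^{n/(1000D^2)}$. Lemma \ref{lem2.1} now shows that $\card\cC\le O(V^{2n})+o(\card\cC)$, as required.

If $h=0$, then $\cC$ lies in a coset of $(q^{-1}\dbZ/\dbZ)^t$, where $q=m^{h_1}\ll X^{1/2}$. We enlarge $\cC$ to this coset and apply orthogonality. This shows that $\lambda_m(\cC)$ is at most $q^t$ times the largest number of $\bfz\in\cZ(m)$ with $\Gamma(\bfz)$ in a given class modulo $q$. Fix $z_{t+1},\ldots,z_n$. The Jacobian determinant of $\Gamma$ with respect to $z_1,\ldots,z_t$ is coprime to $m$ on $\cZ(m)$. By B\'ezout's theorem modulo each $p\mid m$, followed by Hensel's lemma, the tuple $(z_1,\ldots,z_t)$ is confined to $O(1)$ classes modulo $q$. Thus $\lambda_m(\cC)\ll q^tX^{n-t}(X/q)^t=X^n$, and Lemma \ref{lem2.1} again completes the proof.
\end{proof}

\section{The fibres of a dilation}
Lemma \ref{lem3.2} concerns $N$ primes at once. We now convert it into a statement about a single prime, in which the factor $V^{2n}$ is shared among the $N$ primes. The proof combines a pruning argument, in the spirit of Christ's method of refinements \cite{Ch}, with the greedy construction of codes due to Gilbert and Varshamov. A random colouring of primes is used for a related purpose in \cite[\S3]{D2}.

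\begin{lemma}\label{lem4.1}
Let $h<h'$ be consecutive levels with $t_h\ge1$, and let $Q^{-2/3}\le\rho\le1$. Suppose that $\Omega\subset E$ is finite and non-empty, and that $\cI\subset\Omega\times\cP$ has at least $\rho Q\card\Omega$ elements. Then there is a subset $\cI'\subset\cI$, with $\card\cI'\gg\card\cI$, having the following property. For every $p\in\cP$ and every coset $H$ of $G_p(h')$, the set $\{\alpha\in H:(\alpha,p)\in\cI'\}$ meets $O(\rho^{-2}V^{4n/N})$ cosets of $G_p(h)$.
\end{lemma}

\begin{proof}
Form $\cP_0\subset\cP$ by including each prime independently with probability $\frac12$. Let $\cI_0$ be the set of $(\alpha,p)\in\cI$ with $p\in\cP_0$ and $\cE(\alpha)\cap\cP_0=\emptyset$. Only $O(\card\Omega)=o(\card\cI)$ pairs have $p\in\cE(\alpha)$. Each of the other pairs belongs to $\cI_0$ with probability $\gg1$. We may therefore fix $\cP_0$ so that $\card\cI_0\ge2c\card\cI$, for some $c\gg1$. Put $\delta=c\rho$ and $L=\lceil A\rho^{-2}V^{4n/N}\rceil$, where $A$ is a large constant.

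Starting from $\cI_0$, we perform the following operations for as long as either of them removes a pair.
\begin{enumerate}
\item[(a)] If some $\alpha$ occurs in fewer than $\delta Q$ of the remaining pairs, discard these pairs.
\item[(b)] If, for some $p$ and some coset $H$ of $G_p(h')$, the points $\alpha\in H$ for which $(\alpha,p)$ remains meet fewer than $L$ cosets of $G_p(h)$, move these pairs $(\alpha,p)$ to $\cI'$.
\end{enumerate}
Each $\alpha$, and each pair $(p,H)$, is treated at most once. So $\cI'$ has the required property, and (a) discards at most $\delta Q\card\Omega\le\frac12\card\cI_0$ pairs. It is therefore enough to show that no pair survives.

Suppose that a non-empty set $\cI_1$ survives. For each $(\alpha,p)\in\cI_1$ we may then fix $L$ points $\alpha'\in\alpha+G_p(h')$, distinct modulo $G_p(h)$, with $(\alpha',p)\in\cI_1$. We call them the \emph{$p$-successors} of $\alpha$. Fix a point $\alpha^{(0)}$ that occurs in $\cI_1$. A \emph{walk} is a sequence $p_1,\alpha^{(1)},\ldots,p_N,\alpha^{(N)}$ in which the primes are distinct, $(\alpha^{(i-1)},p_i)\in\cI_1$, and $\alpha^{(i)}$ is a $p_i$-successor of $\alpha^{(i-1)}$. At each step there are at least $\delta Q-N\ge\delta Q/2$ choices for the prime. There are thus at least $(\delta QL/2)^N$ walks, and at least $(\delta L/2)^N$ of them share the same sequence $p_1,\ldots,p_N$. We consider only these walks, and put $m=p_1\cdots p_N$.

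Attach to each walk the word whose $i$th letter is the class of $\alpha^{(i)}-\alpha^{(i-1)}$ in $G_{p_i}(h')/G_{p_i}(h)$. Given $\alpha^{(i-1)}$, there are at most $L$ choices for $\alpha^{(i)}$, and at most one if the $i$th letter is prescribed. Hence at most $2^NL^{N/2}$ walks have words that agree with a given word in more than $N/2$ places. A greedy selection now gives at least $(\delta/4)^NL^{N/2}$ walks whose words differ pairwise in at least $N/2$ places.

The difference of the endpoints of two selected walks is $m$-spread. It is non-zero, since the groups $G_{p_i}$ have coprime orders. The endpoints therefore form an $m$-separated subset of $E$ with at least $(\delta/4)^NL^{N/2}$ elements. All the $p_i$ lie in $\cP_0$, and every endpoint $\alpha$ satisfies $\cE(\alpha)\cap\cP_0=\emptyset$. Lemma \ref{lem3.2} applies, and shows that $L\ll\delta^{-2}V^{4n/N}$, with an implicit constant independent of $A$. For large $A$ this is a contradiction.
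\end{proof}

On passing through all the levels we reach the inequality that drives our iteration. Put $C_1=10^6$ and
\begin{equation}\label{4.1}
\theta(\sigma)=C_1K\sigma\big(\sigma^{1/2}+K^{-1/6}\big).
\end{equation}

\begin{theorem}\label{thm4.2}
Let $0<\rho\le1$, and let $E^*\subset E$ and $E'\subset\dbT^t$ be measurable. Suppose that for every $\alpha\in E^*$ there are at least $\rho Q$ primes $p\in\cP$ with $p\circ\alpha\in E'$. Then
$$\meas E^*\ll\rho^{-3K}Q^{\theta(\sigma)-K}\meas E'.$$
\end{theorem}

\begin{proof}
Dilations preserve measure, so $\rho Q\meas E^*\le Q\meas E'$. This is sufficient when $\rho\le Q^{-1/2}$, and we may suppose that $\rho>Q^{-1/2}$.

There are at most $K$ levels $h$ with $t_h\ge1$. By \eqref{3.2}, the factor $V^{4n/N}$ in Lemma \ref{lem4.1} is at most $Q^{64th_1\sigma}$ when $h=0$, and at most $Q^{256ht_h\sigma/D}$ when $h>0$. From \eqref{1.4} and \eqref{3.1} we have
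$$th_1\le\tfrac83\sqrt{2K}D^2\le102K/D,\qquad \sum_{j\ge1}h_jt_{h_j}=\sum_{k\in\cK}\sum_{h_j<k}h_j\le2K.$$
The product of these factors over all levels is therefore at most $Q^{7040K\sigma/D}$. Since $D^{-1}\le90\sigma^{1/2}+K^{-1/6}$, this is at most $Q^{\theta(\sigma)}$.

Let $G$ be the finite group generated by the $G_p$ with $p\in\cP$. Take $\gamma\in\dbT^t$, and suppose that $\Omega=E^*\cap(\gamma+G)$ is non-empty. Apply Lemma \ref{lem4.1} at each level in turn, starting with the set of $(\alpha,p)\in\Omega\times\cP$ for which $p\circ\alpha\in E'$, and replacing $\rho$ by a constant multiple of itself at each stage. We are left with a set $\cI^*$ of $\gg\rho Q\card\Omega$ such pairs. For each $p$, any coset of $G_p$ contains $O(\rho^{-2K}Q^{\theta(\sigma)})$ points $\alpha$ with $(\alpha,p)\in\cI^*$. The condition $p\circ\alpha\in E'$ is invariant under $G_p$, a group of order $p^K>Q^K$. Consequently
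$$\rho Q\card\big(E^*\cap(\gamma+G)\big)\ll\rho^{-2K}Q^{\theta(\sigma)-K}\sum_{p\in\cP}\card\{\alpha\in\gamma+G:p\circ\alpha\in E'\}.$$
This also holds when $\Omega$ is empty. We integrate over $\gamma\in\dbT^t$ and divide by $\card G$ to obtain the theorem.
\end{proof}

\section{Mean values of smooth Weyl sums}
In this section we prove Theorem \ref{thm1.2} with a small excess in the exponent. Put
$$\tau=(9K)^{-2}.$$
Let $Q_1,\ldots,Q_R$ be powers of $2$, let $\cP_j$ be the set of primes in $(Q_j,2Q_j]$ that satisfy \eqref{1.2}, and suppose that each $\cP_j$ is non-empty. There are $O((\log P)^R)$ such tuples $(Q_j)$. With $Y=P/(Q_1\cdots Q_R)$, define
$$F_0(\alpha)=\sum_{1\le y\le Y}e(\psi_\alpha(y)),\qquad F_j(\alpha)=\sum_{p\in\cP_j}F_{j-1}(p\circ\alpha)\quad(1\le j\le R).$$
Write $X_0=Y$ and $X_j=2Q_jX_{j-1}$, so that $1\le X_0\le2^RP^{1/(R+1)}$ and $X_R=2^RP$. Then $|F_j(\alpha)|\le X_j$. Moreover, $F_j$ has the shape considered in \S2, with $X=X_j$. Its coefficients are bounded because an integer $x\le X_R$ has $O(1)$ prime factors satisfying \eqref{1.2}.

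\begin{theorem}\label{thm5.1}
There is an absolute integer $C_2\ge44$ such that, uniformly for $V\ge P^\tau$ and in $Q_1,\ldots,Q_R$, one has
$$\meas\{\alpha\in\dbT^t:|F_R(\alpha)|\ge X_R/V\}\ll V^{C_2K}P^{-K}.$$
\end{theorem}

\begin{proof}
We may suppose that $V^{20000}\le X_R$, for otherwise the estimate is trivial once $C_2\ge20000$. Define
$$E_j(W)=\{\alpha\in\dbT^t:|F_j(\alpha)|\ge X_j/W\},\qquad B_j=\sup_{1\le W\le V}W^{-3K}X_j^K\meas E_j(W).$$
Since $R\ge K^3$, we have $X_0<V^{20000}$. Let $j_0$ be the largest index with $X_{j_0}<V^{20000}$. Then $B_{j_0}\le V^{20000K}$.

Now let $j>j_0$, and put $\sigma_j=\log V/\log X_j$. We have $P^{20000\tau}\le X_j\le2^RP$ and $\frac12P^{1/(R+1)}\le Q_j\le P^{1/K^3}$. Hence \eqref{2.1} holds with $X=X_j$, $Q=Q_j$ and $\sigma=\sigma_j$. Suppose that $1\le W\le V$ and $\alpha\in E_j(W)$. Then
$$\sum_{p\in\cP_j}|F_{j-1}(p\circ\alpha)|/X_{j-1}\ge2Q_j/W.$$
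No term exceeds $1$, and the terms smaller than $1/W$ contribute at most $Q_j/W$. We sort the others into dyadic ranges. This yields an integer $i\ge0$, with $2^i\le W$, such that $p\circ\alpha\in E_{j-1}(2^{-i}W)$ for at least $2^{-i}Q_j/\log P$ primes $p\in\cP_j$. For each $i$, apply Theorem \ref{thm4.2} to the corresponding subset of $E_j(W)\subset E_j(V)$. We find that
$$\meas E_j(W)\ll Q_j^{\theta(\sigma_j)-K}\sum_{1\le2^i\le W}(2^i\log P)^{3K}\meas E_{j-1}(2^{-i}W),$$
and therefore
\begin{equation}\label{5.1}
B_j\ll(\log P)^{3K+1}Q_j^{\theta(\sigma_j)}B_{j-1}.
\end{equation}

It remains to add up the exponents. Write $w=\log V$. We have $\log Q_j\le\log X_j-\log X_{j-1}$, and $X_{j_0}\ge X_{j_0+1}^{1/2}\ge V$. Since $\theta(w/x)$ decreases with $x$, it follows from \eqref{4.1} that
$$\sum_{j>j_0}\theta(\sigma_j)\log Q_j\le\int_w^{\log X_R}\theta(w/x)\d x\le C_1Kw\Big(2+K^{-1/6}\log\frac2\tau\Big).$$
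The last bracket is bounded by an absolute constant. We iterate \eqref{5.1}, and absorb the powers of $\log P$ by using $V\ge P^\tau$. This bounds $B_R$ by a constant times $V^{cK}$, with $c$ absolute. The theorem follows on taking $W=V$ in the definition of $B_R$.
\end{proof}

We now put $u_0=C_2K$ and
$$f(\alpha)=\sum_{x\in\cA}e(\psi_\alpha(x)).$$

\begin{lemma}\label{lem5.2}
One has
$$\int_{\dbT^t}|f(\alpha)|^{2u_0}\d\alpha\ll P^{2u_0-K+\tau u_0+\eps}.$$
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm5.1} with $V=2^iP^\tau$ for $i\ge0$. A dyadic dissection according to the size of $|F_R|$ gives
$$\int_{\dbT^t}|F_R(\alpha)|^{2u_0}\d\alpha\ll P^{2u_0-K}\Big(P^{\tau u_0}+\sum_{i\ge1}(2^iP^\tau)^{-u_0}\Big)\ll P^{2u_0-K+\tau u_0}.$$
Every $x\in\cA$ is counted by at least one of the $O((\log P)^R)$ sums $F_R$. By orthogonality, the moment of $f$ is at most the same moment of their sum, and Minkowski's inequality completes the proof.
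\end{proof}

\section{The proof of Theorem \ref{thm1.2}}
To remove the excess in Lemma \ref{lem5.2} we replace some copies of $f$ by the classical Weyl sum
$$g(\alpha)=\sum_{1\le x\le P}e(\psi_\alpha(x)).$$
A similar enlargement of the range of summation is used in \cite{D1}. For $\beta\in(\dbQ/\dbZ)^t$ of order $q$, and for $\xi\in\dbR^t$, put
$$S(\beta)=\frac1q\sum_{x=1}^qe(\psi_\beta(x)),\qquad I(\xi)=\int_0^1e(\psi_\xi(x))\d x.$$
Write $|\xi|=\max_k|\xi_k|$. By \cite[Theorems 7.1--7.3]{V}, one has
\begin{gather}
S(\beta)\ll q^{\eps-1/k^*},\qquad I(\xi)\ll(1+|\xi|)^{-1/k^*},\label{6.1}\\
g(\beta+P^{-1}\circ\xi)=PS(\beta)I(\xi)+O\big(q(1+|\xi|)\big).\label{6.2}
\end{gather}
The bounds \eqref{6.1} alone would cost about $tk^*$ variables, so we need moment estimates for $S$ and $I$. Much sharper exponents than those below are known (see \cite[Chapters 1 and 2]{ACK}). We include a short proof that applies to every $\cK$.

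\begin{lemma}\label{lem6.1}
When $w\ge44K$, one has
$$\sum_{\beta\in(\dbQ/\dbZ)^t}|S(\beta)|^w<\infty\qquad\text{and}\qquad\int_{\dbR^t}|I(\xi)|^w\d\xi<\infty.$$
\end{lemma}

\begin{proof}
The matrix $M=\big(\binom kl\big)_{k\in\cK,\,1\le l\le t}$ is non-singular, since its determinant is a non-zero multiple of $\det(k^l)$. We shall use the identity
\begin{equation}\label{6.3}
\frac{x^l}{l!}\psi_\xi^{(l)}(x)=\sum_{k\in\cK}\binom kl\xi_kx^k.
\end{equation}

Let $I^*(\xi)$ be the part of the integral $I(\xi)$ over $[\frac12,1]$. By \eqref{6.3}, we have $\max_{1\le l\le t}|\psi_\xi^{(l)}(x)|\gg|\xi|$ throughout this interval. Divide it into $O(1)$ subintervals, on each of which $\psi_\xi'$ is monotone and the maximum is attained by a fixed $l$. Van der Corput's lemma \cite[Chapter VIII, Proposition 2]{St} gives $I^*(\xi)\ll(1+|\xi|)^{-1/t}$. Hence $I^*\in L^w(\dbR^t)$, by \eqref{1.4}. Now
$$I(\xi)=\sum_{j\ge0}2^{-j}I^*(2^{-j}\circ\xi),$$
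and the $j$th term has $L^w$-norm $2^{-j(1-K/w)}\|I^*\|_w$. This proves the second assertion.

Let $H_p$ be the group of elements of $(\dbQ/\dbZ)^t$ whose order is a power of $p$. For $\beta\in H_p$, let $S^*(\beta)$ be the mean value of the periodic function that equals $e(\psi_\beta(x))$ when $p\nmid x$ and $0$ otherwise. Suppose that $\beta$ has order $p^h$, with $h\ge1$. Then, uniformly in $p$ and $h$,
\begin{equation}\label{6.4}
S(\beta)\ll p^{-1/2}\qquad\text{and}\qquad S^*(\beta)\ll p^{-1/2}.
\end{equation}
Indeed, we may assume that $p>K$, and the case $h=1$ follows from Weil's bound. When $h\ge2$, the substitution $x=y+p^{h-1}z$ shows that only the $O(1)$ roots of $p^h\psi_\beta'$ modulo $p$ contribute, so that both sums are $O(p^{-1})$. We claim that, in addition,
\begin{equation}\label{6.5}
S^*(\beta)\ll p^{-h/(20t)}.
\end{equation}
For $h\le10t$ this is contained in \eqref{6.4}. For $h>10t$, put $j=\lceil h/(2t)\rceil$, and consider a class $x=x_0+p^jy$ with $p\nmid x_0$. Modulo $1$, the phase is a polynomial in $y$ of degree less than $2t$. By \eqref{6.3}, one of the coefficients of $y,\ldots,y^t$ has denominator at least $p^{h-jt}/|\det M|\gg p^{2h/5}$. The first bound in \eqref{6.1}, applied to this polynomial, shows that the mean value over $y$ is $O(p^{-h/(6t)})$. This proves \eqref{6.5}.

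At most $p^{ht}$ elements have order $p^h$, and $40K\ge20t(t+1)$. So by \eqref{6.5}, the norm of $S^*$ in $\ell^{40K}(H_p)$ is bounded uniformly in $p$. Further,
$$S(\beta)=\sum_{j\ge0}p^{-j}S^*(p^j\circ\beta),$$
and $\beta\mapsto p^j\circ\beta$ has a kernel of order $p^{jK}$. By Minkowski's inequality, the norm of $S$ in $\ell^{40K}(H_p)$ is also bounded uniformly in $p$. With \eqref{6.4}, this gives
$$\sum_{\beta\in H_p}|S(\beta)|^w=1+O(p^{-2}).$$
By the Chinese remainder theorem, the series in the lemma is the product of these sums over all $p$, and so it converges.
\end{proof}

\begin{lemma}\label{lem6.2}
Suppose that $|g(\alpha)|\ge P^{1-\tau}$. Then $\alpha=\beta+P^{-1}\circ\xi$, for some $\beta\in(\dbQ/\dbZ)^t$ and $\xi\in\dbR^t$ with $|g(\alpha)|\le2P|S(\beta)I(\xi)|$. If moreover $|g(\alpha)|\ge\delta P$, for some fixed $\delta>0$, then $|\xi|$ and the order of $\beta$ are bounded in terms of $\delta$ and $\cK$.
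\end{lemma}

\begin{proof}
We use \cite[Theorem 1.6]{W12}. This asserts that if $l\ge2$, $\tau^{-1}>4l(l-1)$ and $\eta>l\tau$, and if the sum of $e(\alpha_1x+\ldots+\alpha_lx^l)$ over $1\le x\le P$ has modulus at least $P^{1-\tau}$, with $P$ large, then some natural number $q\le P^\eta$ satisfies $\|q\alpha_j\|\le P^{\eta-j}$ for $1\le j\le l$. We may take $l=2K$ and $\eta=1/10$. This gives a representation $\alpha=\beta+P^{-1}\circ\xi$ for which the error term in \eqref{6.2} is $O(P^{1/10})$. The first claim follows, and the second is then a consequence of \eqref{6.1}.
\end{proof}

We can now complete the proof of Theorem \ref{thm1.2}. Let $\mathfrak K$ be the set of $\alpha\in\dbT^t$ with $|g(\alpha)|\ge P^{1-\tau}$. Since $u_0\ge44K$, Lemmata \ref{lem6.1} and \ref{lem6.2} show that
$$\int_{\mathfrak K}|g(\alpha)|^{2u_0}\d\alpha\ll P^{2u_0-K}\sum_\beta|S(\beta)|^{2u_0}\int_{\dbR^t}|I(\xi)|^{2u_0}\d\xi\ll P^{2u_0-K}.$$
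Allowing half of the variables on each side to run over all of $[1,P]$ can only increase the number of solutions counted by $J_{2u_0}(P;\cK)$. We estimate $f$ trivially on $\mathfrak K$, and use Lemma \ref{lem5.2} on its complement. Thus
$$J_{2u_0}(P;\cK)\le\int_{\dbT^t}|f(\alpha)g(\alpha)|^{2u_0}\d\alpha\ll P^{4u_0-K}+P^{4u_0-K-\tau u_0+\eps}\ll P^{4u_0-K}.$$
Larger values of $u$ follow from the bound $|f(\alpha)|\le P$. This proves Theorem \ref{thm1.2}, with $C_0=2C_2$.

\section{The circle method}
We return to the system \eqref{1.1}, which we suppose to be highly non-singular. From now on $K$ is its total degree, and $R=K^3$. Put
$$r=\sum_{k\in\cK}r_k,\qquad\nu=\max_{k\in\cK}r_k,\qquad s_0=2C_0K,$$
and suppose that $s\ge(2C_0+1)K$, so that $s\ge s_0+\nu$. We write points of $\dbT^r$ as $\alpha=(\alpha_{ki})$, and let $m\circ\alpha=(m^k\alpha_{ki})$. Define $\Lambda_j(\alpha)\in\dbT^t$ to have coordinates
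$$\Lambda_{jk}(\alpha)=\sum_{i=1}^{r_k}a_{kij}\alpha_{ki}\qquad(k\in\cK).$$
To allow for both signs of the variables, put $\tilde f(\gamma)=f(\gamma)+f((-1)\circ\gamma)$, and define $\tilde g$ and $\tilde I$ from $g$ and $I$ in the same way. With
$$\cF(\alpha)=\prod_{j\le s_0}\tilde f(\Lambda_j(\alpha))\prod_{s_0<j\le s}\tilde g(\Lambda_j(\alpha)),$$
orthogonality gives
\begin{equation}\label{7.1}
\cN(P)\ge\int_{\dbT^r}\cF(\alpha)\d\alpha.
\end{equation}
Repeated degrees are handled by arranging the equations in layers, as in the work of Brandes and Parsell \cite{BP}.

\begin{lemma}\label{lem7.1}
One has
$$\int_{\dbT^r}\prod_{j\le s_0}|\tilde f(\Lambda_j(\alpha))|\d\alpha\ll P^{s_0-K}.$$
\end{lemma}

\begin{proof}
For $1\le l\le\nu$, let $\cK_l=\{k\in\cK:r_k\ge l\}$, let $K_l$ be the sum of its elements, and put $u_l=C_0K_l$. Then $K_1+\ldots+K_\nu=K$. Divide the indices $j\le s_0$ into blocks of sizes $2u_1,\ldots,2u_\nu$, and apply the inequality between arithmetic and geometric means in each block. It then suffices to estimate
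$$\int_{\dbT^r}\prod_{l=1}^\nu|\tilde f(\Lambda_{j_l}(\alpha))|^{2u_l}\d\alpha$$
for distinct indices $j_1,\ldots,j_\nu$.

For each $k$, the coefficient matrix $M_k$ of the forms $\Lambda_{j_lk}$ with $1\le l\le r_k$ is non-singular. Substitute $(\alpha_{ki})_i=\mathrm{adj}(M_k)(\omega_{kl})_l$. This is a surjective endomorphism of $\dbT^r$, and so the integral is unchanged. If $k\in\cK_l$, then $\Lambda_{j_lk}$ becomes $\det(M_k)\omega_{kl}$. If $k\notin\cK_l$, it becomes an integral linear form in the variables $\omega_{kl'}$ with $l'\le r_k<l$. The $l$th factor of the integrand therefore depends only on the layers $(\omega_{kl'})_{k\in\cK_{l'}}$ with $l'\le l$.

Integrate the $l$th factor over the $l$th layer, keeping the earlier layers fixed. By orthogonality, the result counts the solutions of the system underlying $J_{u_l}(P;\cK_l)$ with variables in $\cA\cup(-\cA)$, each with a weight of modulus $1$. By Minkowski's inequality and Theorem \ref{thm1.2}, the number of these solutions is
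$$O\big(J_{u_l}(P;\cK_l)\big)=O(P^{2u_l-K_l}).$$
The lemma follows on integrating over the layers in the order $l=\nu,\nu-1,\ldots,1$.
\end{proof}

Since Lemma \ref{lem7.1} involves no loss, major arcs of bounded height will suffice. For fixed $Z\ge1$, let $\mathfrak M(Z)$ be the set of points $\alpha=\beta+P^{-1}\circ\xi$ of $\dbT^r$, where $\beta\in(\dbQ/\dbZ)^r$ has order at most $Z$, and $\xi\in[-Z,Z]^r$. For large $P$ this representation is unique.

\begin{lemma}\label{lem7.2}
For each $\delta>0$ there is a number $Z_0$ such that, when $Z\ge Z_0$ and $P$ is large,
$$\int_{\dbT^r\setminus\mathfrak M(Z)}|\cF(\alpha)|\d\alpha\ll\delta P^{s-K}.$$
The implicit constant is independent of $\delta$ and $Z$.
\end{lemma}

\begin{proof}
Suppose that $|\tilde g(\Lambda_j(\alpha))|\ge2\delta P$ for all $j$ with $s_0<j\le s_0+\nu$. Lemma \ref{lem6.2} supplies a natural number $q\ll_\delta1$ with $\|q\Lambda_{jk}(\alpha)\|\ll_\delta P^{-k}$ for all these $j$ and all $k\in\cK$. Any $r_k$ of the forms $\Lambda_{jk}$ of degree $k$ are linearly independent. Solving for the $\alpha_{ki}$, we find that $\alpha\in\mathfrak M(Z_0)$ for some $Z_0$ independent of $P$. Outside $\mathfrak M(Z_0)$, therefore, the product of the factors $\tilde g$ in $\cF$ is $O(\delta P^{s-s_0})$. Now apply Lemma \ref{lem7.1}.
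\end{proof}

\section{The proof of Theorem \ref{thm1.1}}
It remains to evaluate the contribution of the major arcs. Suppose that $\beta\in(\dbQ/\dbZ)^t$ has bounded order $q$, and that $\xi\in\dbR^t$ is bounded. Write $x\in\cA$ as $dy$, in the manner described before \eqref{1.3}. Each $d$ is coprime to $q$, so that $S(d\circ\beta)=S(\beta)$. We apply \eqref{6.2} to the sum over $y\le P/d$, and then use \eqref{1.3}. This gives
$$f(\beta+P^{-1}\circ\xi)=\sum_d\Big(\frac PdS(\beta)I(\xi)+O(1)\Big)=\kappa PS(\beta)I(\xi)+o(P).$$
Since $S((-1)\circ\beta)=S(\beta)$, the same formula holds with $\tilde f$ and $\tilde I$ in place of $f$ and $I$. For $\beta\in(\dbQ/\dbZ)^r$ and $\xi\in\dbR^r$ put
$$\mathscr S(\beta)=\prod_{j=1}^sS(\Lambda_j(\beta)),\qquad\mathscr V(\xi)=\prod_{j=1}^s\tilde I(\Lambda_j(\xi)).$$
Using \eqref{6.2} for the factors $\tilde g$, we infer that for each fixed $Z$,
\begin{equation}\label{8.1}
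\lim_{P\to\infty}P^{K-s}\int_{\mathfrak M(Z)}\cF(\alpha)\d\alpha=\kappa^{s_0}\sum_{\mathrm{ord}(\beta)\le Z}\mathscr S(\beta)\int_{[-Z,Z]^r}\mathscr V(\xi)\d\xi.
\end{equation}
The same relation holds with $|\cF|$, $|\mathscr S|$ and $|\mathscr V|$ in place of $\cF$, $\mathscr S$ and $\mathscr V$. In that version the left hand side is bounded independently of $Z$, by Lemma \ref{lem7.1}, while the sum and the integral on the right are positive and non-decreasing in $Z$. It follows that
$$\mathfrak S=\sum_{\beta\in(\dbQ/\dbZ)^r}\mathscr S(\beta)\qquad\text{and}\qquad\mathfrak I=\int_{\dbR^r}\mathscr V(\xi)\d\xi$$
converge absolutely. Combining \eqref{8.1} with Lemma \ref{lem7.2}, and letting $Z\to\infty$ and $\delta\to0$, we obtain
\begin{equation}\label{8.2}
\int_{\dbT^r}\cF(\alpha)\d\alpha=\big(\kappa^{s_0}\mathfrak S\mathfrak I+o(1)\big)P^{s-K}.
\end{equation}

Now suppose that \eqref{1.1} has non-singular solutions over $\dbR$ and over every $\dbQ_p$. By homogeneity, these may be taken in $(-1,1)^s$ and in $\dbZ_p^s$, respectively. The Chinese remainder theorem and orthogonality express $\mathfrak S$ as the absolutely convergent product
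$$\mathfrak S=\prod_p\lim_{h\to\infty}p^{h(r-s)}M(p^h),$$
where $M(p^h)$ counts the solutions of \eqref{1.1} modulo $p^h$. Each factor is positive by Hensel's lemma, and so $\mathfrak S>0$.

The function $\mathscr V$ is the Fourier transform of the image of Lebesgue measure on $[-1,1]^s$ under the map to $\dbR^r$ defined by the forms in \eqref{1.1}. As $\mathscr V$ is integrable, this measure has a continuous density, whose value at the origin is $\mathfrak I$. The map is a submersion near the non-singular real solution. Hence every small ball about the origin has measure at least a fixed positive multiple of its volume, and $\mathfrak I>0$. Theorem \ref{thm1.1} now follows from \eqref{7.1} and \eqref{8.2}, with $C=2C_0+1$.

\begin{thebibliography}{99}

\bibitem{ACK} G. I. Arkhipov, V. N. Chubarikov and A. A. Karatsuba, \emph{Trigonometric sums in number theory and analysis}, de Gruyter, Berlin, 2004.

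\bibitem{B} J. Bourgain, \emph{On the Vinogradov mean value}, Proc. Steklov Inst. Math. \textbf{296} (2017), 30--40.

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

\bibitem{BP} J. Brandes and S. T. Parsell, \emph{Simultaneous additive equations: repeated and differing degrees}, Canad. J. Math. \textbf{69} (2017), 258--283.

\bibitem{BW16} J. Br\"udern and T. D. Wooley, \emph{The Hasse principle for systems of diagonal cubic forms}, Math. Ann. \textbf{364} (2016), 1255--1274.

\bibitem{BW23} J. Br\"udern and T. D. Wooley, \emph{On Waring's problem for larger powers}, J. Reine Angew. Math. \textbf{805} (2023), 115--142.

\bibitem{CD} S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, preprint (2026), arXiv:2611.29821.

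\bibitem{Ch} M. Christ, \emph{Convolution, curvature, and combinatorics: a case study}, Internat. Math. Res. Notices (1998), no. 19, 1033--1048.

\bibitem{D1} M. Davidson, \emph{Linear bounds and restricted moments in Waring's problem}, preprint (2026), arXiv:2611.38306.

\bibitem{D2} M. Davidson, \emph{Efficient differencing and linear bounds in the Waring--Siegel problem}, preprint, version of 1 December 2026, arXiv:2611.38310; later versions jointly with T. D. Wooley.

\bibitem{M} H. L. Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Math. \textbf{227}, Springer, Berlin, 1971.

\bibitem{St} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, Princeton, 1993.

\bibitem{V} R. C. Vaughan, \emph{The Hardy--Littlewood method}, second edition, Cambridge University Press, Cambridge, 1997.

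\bibitem{W97} T. D. Wooley, \emph{On exponential sums over smooth numbers}, J. Reine Angew. Math. \textbf{488} (1997), 79--140.

\bibitem{W12} T. D. Wooley, \emph{Vinogradov's mean value theorem via efficient congruencing}, Ann. of Math. (2) \textbf{175} (2012), 1575--1627.

\bibitem{W19} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. London Math. Soc. (3) \textbf{118} (2019), 942--1016.

\end{thebibliography}
\end{document}
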